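\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\df}{\overset{def}{=}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\begin{document}

\title[Generic dispersive systems in dimension two]{Global solutions for quadratic dispersive systems with generic space-time resonances in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a two-dimensional dispersive system with a quadratic nonlinearity, either in the plane with interactions at bounded frequencies, or on the lattice. We prove that, for generic dispersion relations, small localized data give rise to global solutions which scatter, whatever the nonlinearity. Neither rotational symmetry nor a null condition is needed. Caustics, degenerate space-time resonances and iterated space-time resonances are allowed. As an application, the rest state of a generic pinned anharmonic crystal is asymptotically stable.
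\end{abstract}
\maketitle

\begin{quote}
\footnotesize\tableofcontents
\end{quote}

\section{Introduction}

\subsection{The set up}

Let the space variable $x$ belong to $\R^2$ or to $\Z^2$. We study the system
\begin{equation}\label{system}
\left\{\begin{array}{l}
\partial_t u_a-i\Lambda_a(D)u_a=\mathcal N_a(u),\qquad a=1,\dots,N,\\
u(t=0)=u_0.
\end{array}\right.
\end{equation}
Negative indices stand for complex conjugates: $u_{-a}\df\overline{u_a}$ and $\Lambda_{-a}(\xi)\df-\Lambda_a(-\xi)$. Each $\mathcal N_a$ is a finite sum of pseudo-products $\Pi_m(u_{a_1},\dots,u_{a_n})$ of degrees $n\ge2$, with indices of either sign and smooth symbols:
$$
\mathcal F\,\Pi_m(g_1,\dots,g_n)(\xi)\df\int_{\xi_1+\dots+\xi_n=\xi}m(\xi_1,\dots,\xi_n)\,\widehat{g_1}(\xi_1)\cdots\widehat{g_n}(\xi_n).
$$
The frequencies are as follows.
\begin{itemize}
\item On $\Z^2$, they range over the torus $\Omega=\Omega_0=\mathbb T^2$, and no restriction is imposed.
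\item On $\R^2$, only bounded frequencies interact, as in the work of Bernicot and Germain \cite{BG2}. We fix closed discs $\Omega_0\subsetneq\Omega$ centered at the origin, and assume that $\xi_1,\dots,\xi_n$ and their sum lie in $\Omega_0$ on the support of each symbol. The other frequencies evolve linearly, so we take $\widehat{u_0}$ supported in $\Omega_0$.
\end{itemize}
The dispersion relations $\Lambda_a$ are real-valued, and analytic near $\Omega$.

In dimension two, linear waves decay at best like $1/t$, so a quadratic nonlinearity is at least critical. The second Picard iterate of \eqref{system} was described in \cite{BG2} for a generic resonant structure. Here we ask about the solution itself: {\bf are small localized solutions of a generic system global and asymptotically linear, without any help from a symmetry or from the structure of the nonlinearity?}

\subsection{Space-time resonances}

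\subsubsection{Modes and triads}
A \emph{mode} is a pair $p=(a,\xi)$ with $a\in\{\pm1,\dots,\pm N\}$ and $\xi\in\Omega$. Its conjugate is $\bar p=(-a,-\xi)$. We write
$$
\Lambda(p)\df\Lambda_a(\xi),\qquad V(p)\df\nabla\Lambda_a(\xi),\qquad H(p)\df\operatorname{Hess}[\Lambda_a](\xi),
$$
and call $V(p)$ the velocity. A \emph{triad} $(p_1,p_2;p_3)$ consists of two \emph{sources} and an \emph{outcome}, with $\xi_1+\xi_2=\xi_3$. We use the coordinates $(\xi,\eta)=(\xi_3,\xi_1)$ and abbreviate $V_j=V(p_j)$, $H_j=H(p_j)$. The phase
$$
\phi\df\Lambda(p_1)+\Lambda(p_2)-\Lambda(p_3)
$$
satisfies $\nabla_\eta\phi=V_1-V_2$, $\nabla_\xi\phi=V_2-V_3$ and $\operatorname{Hess}_\eta[\phi]=H_1+H_2$. The time, space and space-time resonant sets are
$$
\mathcal T\df\{\phi=0\},\qquad\mathcal S\df\{\nabla_\eta\phi=0\},\qquad\mathcal R\df\mathcal T\cap\mathcal S.
$$
We need a few more objects.
\begin{itemize}
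\item A triad of $\mathcal R$ is \emph{degenerate} if $\det(H_1+H_2)=0$. The set of outcomes of such triads is denoted $\mathcal D$.
\item A \emph{chain} is a finite sequence of triads of $\mathcal R$ in which the outcome of each triad is a source of the next.
\item $\mathcal O_\mu$ is the set of outcomes of the triads of $\mathcal S$ with $\phi=\mu$.
\item The rotational curvature of $\phi$ is
$$
J\df\det\begin{pmatrix}0&(\nabla_\eta\phi)^t\\ \nabla_\xi\phi&\nabla_\xi\nabla_\eta\phi\end{pmatrix}=(V_1-V_2)^\perp\cdot H_2(V_2-V_3)^\perp.
$$
\end{itemize}

\subsubsection{The generic resonant structure}
Our assumptions bear only on the dispersion relations.
\begin{itemize}
\item[(H1)] Each $\nabla\Lambda_a$ takes any given value at finitely many points of $\Omega$. The function $\det H$ and its gradient have no common zero.

\smallskip
\item[(H2)] $\nabla_\xi\phi\ne0$ on $\mathcal R$. At a degenerate triad, the kernel of $H_1+H_2$ is a line $\R e$, and one of the following holds:
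\begin{align*}
&\text{(fold)}&&\partial_e^3\Lambda(p_1)\ne\partial_e^3\Lambda(p_2),\quad H_2e\wedge\nabla_\xi\phi\ne0;\\
&\text{(cusp)}&&p_1=p_2,\quad\partial_e^4\Lambda(p_1)\ne0,\quad\nabla\det H(p_1)\wedge\nabla_\xi\phi\ne0.
\end{align*}

\item[(H3)] Chains have bounded length. A mode of $\mathcal D$ has $\det H\neq0$ and is not a source of a triad of $\mathcal R$. No triad of $\mathcal T$ has both sources in $\mathcal D$.

\smallskip
\item[(H4)] There is $\mu_0>0$ with the following property. Given a mode $p_3$ and $|\mu|,|\mu'|\le\mu_0$, only finitely many triads with outcome $p_3$ and $\phi=\mu$ satisfy $J=0$ or $p_1\in\mathcal O_{\mu'}$.

\smallskip
\item[(H5)] For each $\xi$, only finitely many triples of modes have equal velocities and total frequency $\xi$.
\end{itemize}

The first sentence of (H2) is condition (A2) of \cite{BG2}. That paper also assumes that $\det H$ never vanishes and, in its condition (A1), that there is no degenerate triad. Neither property is dense. On the torus $\det H$ always vanishes somewhere, because $\Lambda_a$ has a maximum and a minimum. A cusp is a transverse intersection of the curves $\{\Lambda_a(2\eta)=2\Lambda_b(\eta)\}$ and $\{\det H(b,\eta)=0\}$, so it persists under perturbation. A theorem on generic systems must therefore allow for both degeneracies.

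\subsection{Previous results}

The method of space-time resonances is due to Germain, Masmoudi and Shatah \cite{GMS}; see also Gustafson, Nakanishi and Tsai \cite{GNT}. Curved resonant sets on which the nonlinearity does not vanish were first handled by Germain \cite{Ge}, in dimension three, under a separation condition which forbids chains of length two. The three-dimensional theory was then developed by Ionescu and Pausader \cite{IP}, Guo, Ionescu and Pausader \cite{GIP}, and Deng \cite{De}.

In dimension two, Bernicot and Germain \cite{BG2} showed that such a resonance creates a logarithmic singularity in the Fourier transform of the profile of the second iterate. Global solutions were later constructed by Deng, Ionescu and Pausader \cite{DIP} for the electron Euler--Maxwell system, and by the same authors with Pusateri \cite{DIPP} for gravity-capillary waves. Zhu \cite{Z1} treated semilinear Klein--Gordon systems with iterated but non-degenerate resonances. He also showed that small solutions may blow up when his non-degeneracy conditions fail \cite{Z2}.

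These three existence theorems concern isotropic equations, and the rotation vector field is essential to their proofs: it provides smoothness of the profile along its singular circles. We know of no earlier result for generic anisotropic systems in dimension two.

On $\Z^2$, caustics slow the decay of Klein--Gordon waves to $t^{-3/4}$ \cite{BoG,CI}. The small data theorems which follow from linear decay \cite{SK,BoG,CI} require powers well above the quadratic one.

Finally, in dimension one a generic space-time resonance makes the second iterate unbounded in $L^2$ (see \cite{BG1} and \cite[Section 2.1]{BG2}). Thus two is the lowest dimension in which the answer to our question can be positive.

\subsection{Main results and organisation of the paper}

\subsubsection{Global existence and scattering}
Sections \ref{secgeom}, \ref{secmulti} and \ref{secglobal} contain the proof of the following theorem.

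\begin{theorem}\label{main}
Assume {\rm(H1)--(H5)}. There exist $s,\beta>0$ and, for every nonlinearity as above, a number $\epsilon_0>0$ with the following property. If $\|u_0\|_{L^{2,s}}\le\epsilon\le\epsilon_0$, then the solution of \eqref{system} exists for all $t\ge0$, and there is $u_\infty\in L^2$ such that
$$
\|u(t)\|_{L^\infty}+\|u(t)-e^{it\Lambda(D)}u_\infty\|_{L^2}\lesssim\epsilon\langle t\rangle^{-\beta}.
$$
\end{theorem}

\subsubsection{Genericity}
The next theorem is proved in the Appendix. On $\mathbb T^2$, ``polynomial'' means trigonometric polynomial.

\begin{theorem}\label{generic}
Fix arbitrary analytic dispersion relations $\Lambda^0_1,\dots,\Lambda^0_N$ and an integer $d\ge240$. Let $P$ range over the $N$-tuples of real polynomials of degree at most $d$. Then $\Lambda^0+P$ satisfies {\rm(H1)--(H5)} for all $P$ outside a closed set of measure zero. The same is true within the class of even functions.
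\end{theorem}

Thus, for an open and dense set of dispersion relations, small localized solutions scatter for \emph{every} nonlinearity. Section \ref{seccrystal} applies this to anharmonic crystals.

\begin{remark}
The exponent $\beta$ is small and $s$ is large; we do not claim optimal values. We treat neither unbounded frequencies nor closed chains, so Theorem \ref{main} does not contain the results of \cite{DIP,DIPP,Z1}.
\end{remark}

\subsubsection{Idea of the proof}
We make no attempt to propagate a decay rate close to $1/t$. Instead we estimate, pointwise in frequency, the piece of the profile created at times $t\sim T$. This piece is essentially an integral of earlier pieces over the curve $\{\eta:\phi(\xi,\eta)=0\}$. That operation is critical in $L^\infty_\xi$, whether or not there are caustics, so any small power of $T$ gained will close the argument. There are four mechanisms.
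\begin{itemize}
\item Near $\mathcal R$ there is no gain in size, but the outcome lives close to a curve. By (H4), it is small when it is integrated again.
\item Away from $\mathcal S$, two waves created long before time $T$ do not meet.
\item Two waves created late are both small, so their product is smaller still.
\item A wave created early acts on a wave created late as a Radon transform, which is smoothing in $L^q$. We take $q$ so large that the return to $L^\infty$ is almost free.
\end{itemize}

Several ingredients come from earlier work. We use Shatah's normal form \cite{Sh} and the representation of a solution by modulated free waves, as in Bourgain's spaces \cite{Bo}. The splitting of the profile into a regular part and a part concentrated near the outcomes goes back to \cite{Ge,IP}. Measuring scattering amplitudes in H\"older-type norms is an idea of Friedrichs and Faddeev \cite{Fa}, and multilinear bounds through sublevel sets of the phase are developed in \cite{COS}. The smoothing estimate is of the type studied by H\"ormander \cite{Ho} and Phong and Stein \cite{PS}; the function $J$ also appears in the energy estimates of \cite{DIPP}.

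\subsection{Notations}
\begin{itemize}
\item The Fourier transform is unitary, $\check f$ is the inverse transform of $f$, and $\|f\|_{L^{2,s}}\df\|\langle x\rangle^sf\|_2$.
\item The letter $c$ denotes a small positive exponent, which may change from line to line. It depends only on $\Lambda$, $\Omega_0$, $\Omega$ and the covering fixed in Section \ref{seccover}.
\item For $0<r\le1$, a set of frequencies is \emph{$r$-thin} if it is covered by $O(1/r)$ discs of radius $r$.
\item The kernel $\check m$ of a pseudo-product decays rapidly. Hence $\Pi_m$ obeys H\"older's inequality, with constant $O(\|\check m\|_1)$. Since frequencies are bounded, $\|u\|_\infty\lesssim\|u\|_2$. In particular, \eqref{system} is an ordinary differential equation in $L^2$.
\end{itemize}

\section{The resonant structure}\label{secgeom}

\subsection{Consequences of analyticity}

By ``subanalytic'' we mean globally subanalytic; the torus is viewed as a subset of $\R^4$. This class contains the sets defined by analytic equations and inequalities on compact boxes. It is stable under Boolean operations and projections. We use the following facts, for which we refer to \cite{DM}.
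\begin{itemize}
\item[(S1)] The fibers of a subanalytic set under a projection have a bounded number of connected components.
\item[(S2)] A subanalytic function of $\rho>0$ which tends to $0$ with $\rho$ is bounded near $0$ by a positive power of $\rho$. In particular (\L ojasiewicz), if $g\ge0$ is continuous and subanalytic on a compact set and vanishes somewhere, then $\operatorname{dist}(\cdot,g^{-1}(0))\lesssim g^c$.
\item[(S3)] If a subanalytic set projects onto a set of dimension $k$, with fibers of dimension at most $l$, then its dimension is at most $k+l$. Projection and closure do not increase dimension.
\end{itemize}

\begin{lemma}\label{finite}
Let $g(x,y)\ge0$ be continuous and subanalytic on a compact subanalytic set $K$. Assume that $g(x,\cdot)$ has finitely many zeros for each $x$. Then, uniformly in $x$ and $0<\rho\le1$, the set $\{y:(x,y)\in K,\ g(x,y)\le\rho\}$ is covered by $O(1)$ balls of radius $O(\rho^c)$.
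\end{lemma}

\begin{proof}
By (S1), these sets have $O(1)$ components. Let $D(\rho)$ be the supremum, over $x$, of the diameters of the components. It is a monotone subanalytic function. If it did not tend to $0$, we could pass to a Hausdorff limit of components and find a connected set of positive diameter on which some $g(x_0,\cdot)$ vanishes. Hence $D(\rho)\lesssim\rho^c$ by (S2).
\end{proof}

\subsection{The phase near a space-time resonance}

By (H3) and compactness, $\mathcal D$ has a closed neighborhood $\mathcal D^*$ which still has the three properties listed in (H3). A \emph{weight} for the index $a$ is one of the functions
$$
w(\xi)=1\qquad\text{or}\qquad w(\xi)=1+|\xi-\xi_*|^{-1/2}\quad\text{with }(a,\xi_*)\in\mathcal D^*.
$$
Weights are bounded in $L^3(\Omega)$, and their reciprocals are bounded in $C^{1/2}$. For a closed ball $K$ in the space of triads, set
\begin{align*}
\Sigma_K&\df\{(\phi(\xi,\eta),\xi):(\xi,\eta)\in K\cap\mathcal S\},\\
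E_K(\mu,\rho)&\df\{\xi:\ |\phi-\mu|\le\rho\text{ and }|\nabla_\eta\phi|\le\rho\text{ at some }(\xi,\eta)\in K\}.
\end{align*}

\begin{lemma}\label{local}
Let $K$ be a sufficiently small ball centered at a point of $\mathcal R$. The following statements hold uniformly in $\mu\in\R$, $0<h\le\frac12$ and $0<\rho\le1$.
\begin{itemize}
\item[(i)] There is a weight $w_\mu$, independent of $h$, such that
$$
|\{\eta:(\xi,\eta)\in K,\ |\phi-\mu|\le h\}|\lesssim h|\log h|\,w_\mu(\xi).
$$
\item[(ii)] The set $E_K(\mu,\rho)$ is $\rho^c$-thin, and $\operatorname{dist}((\mu,\xi),\Sigma_K)\lesssim\rho^c$ on it.
\item[(iii)] For each $\xi$, the function $\phi(\xi,\cdot)$ has finitely many critical points in $K$.
\end{itemize}
\end{lemma}

\begin{proof}
\underline{Step 1: a normal form.} Let $(\xi_0,\eta_0)$ be the center of $K$. Take orthonormal coordinates $(y_1,y)$ for $\eta-\eta_0$ which diagonalize $\operatorname{Hess}_\eta[\phi]$ at the center, with $y$ along $e$ in the degenerate case. At a cusp, take them for $\eta-\xi/2$ instead. The Morse lemma with parameters replaces $y_1$ by an analytic coordinate $z$ such that
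$$
\phi=\pm z^2+g(y,\xi).
$$
At the center, $\nabla_\xi g=\nabla_\xi\phi\ne0$. Moreover:
\begin{itemize}
\item At a non-degenerate triad, $\partial_y^2g\ne0$.
\item At a fold, $\partial_y^3g=\partial_e^3\Lambda(p_1)-\partial_e^3\Lambda(p_2)$ and $\nabla_\xi\partial_yg=-H_2e$.
\item At a cusp, $\phi$ is even in $(y_1,y)$, so $g$ is even in $y$. We have $\partial_y^4g=2\partial_e^4\Lambda(p_1)$ at the center, and $\partial_y^2g(0,\xi)$ is the product of $\det H(\xi/2)$ by a non-vanishing function.
\end{itemize}
By the Weierstrass preparation theorem, for small $\mu$ the function $g-\mu$ is a non-vanishing factor times a monic polynomial $Q$ in $y$. After a translation of $y$ depending on $(\mu,\xi)$, it reads respectively
$$
Q=y^2+\alpha_0,\qquad Q=y^3+\alpha_1y+\alpha_0,\qquad Q=y^4+\alpha_1y^2+\alpha_0,
$$
with $\alpha_j=\alpha_j(\mu,\xi)$. At the center, $\nabla_\xi\alpha_0$ is a non-zero multiple of $\nabla_\xi g$. In the last two cases, $\nabla_\xi\alpha_1$ is, modulo $\nabla_\xi g$, a non-zero multiple of $\nabla_\xi\partial_yg$ or of $\nabla_\xi\partial_y^2g$. By (H2), $(\mu,\alpha_0,\alpha_1)$ are therefore local coordinates in the $(\mu,\xi)$ space. In the first case, we choose any $\alpha_1$ for which this is true.

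Let $\xi_*(\mu)$ be the point where $\alpha_0=\alpha_1=0$. Fix $\mu_1>0$ so that all of the above holds for $|\mu|\le\mu_1$ and so that, in the degenerate cases, the mode with frequency $\xi_*(\mu)$ lies in $\mathcal D^*$. Take $K$ so small that $|\phi|\le\mu_1/2$ on $K$. Then (i) is trivial for $|\mu|>\mu_1$, and (iii) follows from Rolle's theorem.

\step{Step 2: proof of (i).} Integrating first in $z$, we bound the measure by a constant times
$$
h\int_{|y|\le1}(|Q(y)|+h)^{-1/2}\,dy.
$$
Let $D(y)$ be the distance from $y$ to the set of complex roots of $Q$, and note that $\int(D^2+h)^{-1/2}dy\lesssim|\log h|$. In the first case $|Q|\ge D^2$, and we take $w_\mu=1$.

In the other two cases, it is enough to prove that $|Q|\gtrsim|\xi-\xi_*(\mu)|\,D^2$. The largest modulus $\varrho$ of a root satisfies
$$
1\gtrsim\varrho^2\gtrsim|\alpha_0|+|\alpha_1|\gtrsim|\xi-\xi_*(\mu)|.
$$
The roots of the cubic add up to zero, so one of them is at distance at least $\varrho/2$ from $y$. Hence $|Q|\gtrsim\varrho D^2$. The roots of the quartic form two opposite pairs. If $|y|\le\varrho/2$, both roots of modulus $\varrho$ are at distance at least $\varrho/2$ from $y$. Otherwise, this is true of one root in each pair. Hence $|Q|\gtrsim\varrho^2D^2$.

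\step{Step 3: proof of (ii).} The bound on the distance is the \L ojasiewicz inequality for $|\nabla_\eta\phi|$ on $K$. At a point of $\Sigma_K$, the polynomial $Q$ has a multiple root. In the coordinates $(\mu,\alpha_0,\alpha_1)$, the set $\Sigma_K$ thus lies in the product of the $\mu$ axis by a fixed algebraic curve. The sections $\mu=\text{const}$ of its $O(\rho^c)$-neighborhood are therefore $\rho^c$-thin.
\end{proof}

\subsection{Covering the time resonant set}\label{seccover}

Cover the triads of $\mathcal T$ with frequencies in $\Omega_0$ by the interiors of finitely many small closed balls $K$ centered on $\mathcal T$. Each ball has two source projections and one outcome projection, which are compact sets of modes. If the balls are small enough, then $|\phi|\le\mu_0$ on each of them, and each is of one of two kinds.
\begin{itemize}
\item A \emph{regular} ball does not meet $\mathcal S$. At least one of its source projections is disjoint from $\mathcal D^*$.
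\item A \emph{resonant} ball is centered on $\mathcal R$ and satisfies Lemma \ref{local}. Both of its source projections are disjoint from $\mathcal D^*$.
\end{itemize}
For resonant balls, write $K'\to K$ if the outcome projection of $K'$ meets a source projection of $K$. Let $\ell\ge1$ bound the length of chains. When the radii are small enough, there is no path $K_1\to\dots\to K_{\ell+1}$: otherwise, letting the radii tend to zero would produce a chain of length $\ell+1$.

The \emph{generation} $k(K)\in\{1,\dots,\ell\}$ is the largest number of balls in a path ending at $K$. Thus
\begin{equation}\label{generation}
K'\to K\quad\Longrightarrow\quad k(K')<k(K).
\end{equation}
This covering is fixed from now on.

\section{Multilinear bounds}\label{secmulti}

\subsection{Statement of the result}

Let $\sigma>0$ be small compared to all the exponents $c$ below. For $0\le k\le\ell$, set
$$
\theta_k=\sigma^{3+2k},\quad\kappa=\sigma^2\theta_\ell,\quad\frac1q=\sigma^2\kappa,\quad\delta=\frac{\sigma^2}{q},\quad\delta_k=5^{k-\ell}\delta,\quad\gamma=\delta_0,
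$$
and let $M=\lceil20/\theta_0\rceil$. Implicit constants may depend on $\sigma$.

Fix an index $a$, which we omit from the notation, and $T\ge1$. Consider functions of $\xi$ supported in $\Omega_0$, and let $w$ denote any weight.
\begin{itemize}
\item A \emph{regular atom} is a function $wg$ with
$$
\|g\|_q\le T^{-\kappa}\qquad\text{and}\qquad\|g\|_\infty\le T^{-\kappa+16/q}.
$$
\item A \emph{singular atom} is a function $f$ with
$$
|f|\le T^{\delta_k}\,w\,\one_{E_K(\mu,T^{-\theta_k})}.
$$
Here $\mu\in\R$, and $K$ is a resonant ball of generation $k$ and outcome index $a$.
\end{itemize}
Let $X_T$ be the space whose unit ball is the closed convex hull, in $L^2$, of all the atoms. We have
\begin{equation}\label{embed}
\|f\|_1+\|f\|_2\lesssim T^{-\kappa}\|f\|_{X_T},\qquad\|f\|_{X_T}\lesssim T^\kappa\|f/w\|_\infty.
\end{equation}
The first bound follows from H\"older's inequality, since $w\in L^3$ and the support of a singular atom has measure $O(T^{-c\theta_\ell})$. The second is clear. We also use the norm
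$$
\|f\|_{Y_T}\df\|f\|_{X_T}+\max_{0\le j\le M}T^{-1-(1+\gamma)j}\|f\|_{C^j}.
$$

Fix a smooth function $\chi$ supported in $[\frac12,2]$, with $\sum_{j\in\Z}\chi(2^{-j}t)=1$ for $t>0$. Given indices $a,a_1,\dots,a_n$, write $\phi=\sum_j\Lambda_{a_j}(\xi_j)-\Lambda_a(\xi)$ and
$$
B_T^\mu(f_1,\dots,f_n)(\xi)\df\int_\R\chi\Big(\frac tT\Big)\int_{\xi_1+\dots+\xi_n=\xi}e^{it(\phi-\mu)}\,m\,\prod_{j=1}^nf_j(\xi_j)\,dt.
$$

\begin{proposition}\label{multi}
Assume either that $n\ge3$, or that $n=2$ and $m$ is supported in a ball $K$ of the covering. Then, for $T\ge2$, $1\le R_j\le2T$ and $\mu\in\R$,
$$
\|B_T^\mu(f_1,\dots,f_n)\|_{X_T}\lesssim T^{-\gamma}\langle\mu\rangle^{-2}\prod_{j=1}^n\|f_j\|_{Y_{R_j}}.
$$
\end{proposition}

The proof relies on four lemmas, which are stated and proved in Section \ref{secinter}.

\subsection{Proof of Proposition \ref{multi}}

\underline{Step 0: reductions.} We may assume that $T$ is large and that $\|f_j\|_{Y_{R_j}}\le1$. Everything in Section \ref{secgeom} is symmetric in the two sources, so we may also assume that $R_1\ge R_2\ge\dots\ge R_n$. We write $B$ for $B_T^\mu(f_1,\dots,f_n)$.

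The time integral is $O(T\langle T(\phi-\mu)\rangle^{-L})$ for every $L$. Since $\phi$ is bounded, \eqref{embed} settles the case of large $|\mu|$, and we assume $|\mu|\lesssim1$. With $h\df T^{\gamma-1}$, we have
\begin{equation}\label{majorant}
|B(\xi)|\lesssim T^\gamma\,\frac1h\int_{\xi_1+\dots+\xi_n=\xi}\one_{|\phi-\mu|\le h}\,|m|\prod_j|f_j(\xi_j)|+T^{-10}\prod_j\|f_j\|_2.
\end{equation}
Three remarks will be used repeatedly.
\begin{itemize}
\item By \eqref{embed}, a contribution bounded by $T^{-\kappa-\gamma}$ times a weight is acceptable.
\item $B$ is multilinear and continuous on $L^2$. We may therefore replace $f_j$ by an atom of $X_{R_j}$ whenever we do not use its derivatives. Every such atom is $O(T^\delta w)$ for some weight $w$.
\item If $n\ge4$, we freeze $\xi_4,\dots,\xi_n$ in pointwise estimates, and use only that $\|f_j\|_1\lesssim1$ for $j\ge4$.
\end{itemize}

\step{Step 1: near the space resonances.} Define $\nabla'\phi$ and $\rho$ as follows.
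\begin{itemize}
\item If $n=2$, then $\nabla'\phi=V_1-V_2$. If $K$ is resonant of generation $k$, then $\rho=T^{-\theta_k}$. If $K$ is regular, $\rho$ is a constant in $(0,1)$ smaller than $\min_K|\nabla'\phi|$.
\item If $n\ge3$, then $\nabla'\phi$ is the gradient in $(\xi_1,\xi_2)$ at fixed $\xi_1+\xi_2+\xi_3$, and $\rho=T^{-\theta_1}$. This gradient vanishes exactly when the first three inputs have equal velocities.
\end{itemize}
With a smooth function of $\nabla'\phi/\rho$, split $m$ into a part supported in $|\nabla'\phi|\le\rho$ and a part supported in $|\nabla'\phi|\ge\rho/2$. We estimate here the first part, which vanishes for a regular ball.

Let $n=2$, with $K$ resonant of generation $k$. Weights are bounded on the source projections of $K$. By \eqref{generation}, the singular atoms which meet these projections have generation less than $k$. So $|f_j|\lesssim T^{\delta_{k-1}}$ there, and Lemma \ref{local}(i) bounds the contribution by
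$$
T^{\gamma+2\delta_{k-1}}(\log T)\,w_\mu\one_{E_K(\mu,T^{-\theta_k})}+T^{-10}.
$$
Since $2\delta_{k-1}+3\gamma\le\delta_k$, the first term is $O(T^{-\gamma})$ times a singular atom.

Let $n\ge3$. By (H5) and Lemma \ref{finite}, once $\xi_1+\xi_2+\xi_3$ is fixed, $\xi_1$ lies in $O(1)$ discs of radius $O(\rho^c)$. Lemma \ref{trilinear} gives the bound $T^{4\delta-c\theta_1}\le T^{-2\kappa}$.

From now on, $m$ denotes the part of the symbol supported in $|\nabla'\phi|\ge\rho/2$.

\step{Step 2: the case $R_1\le T^{1-\theta_0}$.} Integrate by parts $M$ times in the direction of $\nabla'\phi$. Each integration gains
$$
(T\rho)^{-1}(R_1^{1+\gamma}+\rho^{-1})\lesssim T^{-\theta_0/2}.
$$
Thus $|B|\lesssim T^4T^{-M\theta_0/2}\le T^{-6}$. From now on $R_1>T^{1-\theta_0}$, and $f_1$ is an atom.

\step{Step 3: pointwise bounds.} Set $w_*=w_\mu$ if $n=2$ and $K$ is resonant, and $w_*=1$ otherwise. Suppose that $|f_j|\le A_jT^\delta w_j$ for $j\le\min(n,3)$, where the $w_j$ are weights. Insert in \eqref{majorant} Lemma \ref{local}(i) for a resonant ball, Lemma \ref{curve} for a regular ball, or Lemma \ref{trilinear} for $n\ge3$. This gives
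\begin{equation}\label{critical}
|B|\lesssim T^{4\delta}\,w_*\prod_jA_j.
\end{equation}
We claim that, when $A_j\lesssim1$, this improves to
\begin{equation}\label{small}
|B|\lesssim T^{-2\kappa}
\end{equation}
if the integrand is supported in one of the following regions:
\begin{itemize}
\item[(a)] $\xi_1$ or $\xi_2$ belongs to a given set $E_{K'}(\mu',T^{-\sigma\theta_{k'}})$, where $K'$ is a resonant ball of generation $k'$ with the corresponding outcome index;
\item[(b)] $\xi_1$ belongs to a given disc of radius $T^{-\sigma}$;
\item[(c)] $n=2$ and $|J|\le T^{-\sigma}$.
\end{itemize}

If $n\ge3$, Lemmas \ref{local}(ii) and \ref{trilinear} give the bound $T^{4\delta-c\sigma\theta_\ell}$. This suffices because $\kappa=\sigma^2\theta_\ell$.

Let $n=2$. In case (a), apply Lemma \ref{finite} with $x=(\xi,\mu,\mu')$, $y=\eta$ and
$$
g=|\phi-\mu|+\operatorname{dist}((\mu',\xi_j),\Sigma_{K'}),
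$$
where $j=1$ or $2$. Its hypothesis holds by (H4). In view of Lemma \ref{local}(ii), the variable $\eta$ in \eqref{majorant} lies in $O(1)$ discs of radius $r\lesssim T^{-c\sigma\theta_{k'}}$. Lemma \ref{curve} then gives
$$
|B|\lesssim T^{4\delta}\rho^{-1}r^{1/2}.
$$
If $K$ is regular, $\rho$ is a constant. If $K$ is resonant of generation $k$, the integrand vanishes unless $k'<k$, and then $\rho^{-1}\le T^{\sigma^2\theta_{k'}}$. In both cases \eqref{small} follows.

Cases (b) and (c) are treated in the same way, with $r\lesssim T^{-c\sigma}$ and $\rho^{-1}\lesssim T^{\theta_1}$. For (c), use (H4) and Lemma \ref{finite} with $g=|\phi-\mu|+|J|$. This proves the claim.

By (a), we are done if $f_1$ is a singular atom. So let $f_1=wg$ be a regular atom.

\step{Step 4: the case $R_2\ge T^\sigma$.} Take $f_2$ to be an atom. If it is singular, (a) applies. If it is regular, \eqref{critical} gives
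$$
|B|\lesssim T^{4\delta}(R_1R_2)^{-\kappa(1-16\sigma^2)}w_*\le T^{-\kappa-\gamma}w_*,
$$
because $R_1R_2\ge T^{1+\sigma-\sigma^3}$ and $\delta=\sigma^4\kappa$.

\step{Step 5: the case $R_2<T^\sigma$.} By (b), we may replace $w$ by its restriction $\widetilde w$ to the complement of the disc of radius $T^{-\sigma}$ around its singular point, if it has one. Then $\widetilde w\lesssim T^{\sigma/2}$. If $n=2$, by (c) we may also insert in $m$ a smooth cut-off to $|J|\ge T^{-\sigma}/2$. Consider the linear operator
$$
\mathcal Ag\df\frac1{w_*}B_T^\mu(\widetilde wg,f_2,\dots,f_n).
$$
By \eqref{critical}, $\|\mathcal A\|_{L^\infty\to L^\infty}\lesssim T^{4\delta}$. We claim that
\begin{equation}\label{smoothing}
\|\mathcal A\|_{L^2\to L^2}\lesssim T^{-\sigma}.
\end{equation}

If $n=2$, apply Lemma \ref{radon} to the amplitude $m\,f_2(\xi-\eta)$. Since $R_2<T^\sigma$, it gives the bound $T^{-1/2+C\sigma}$, with $C$ absolute.

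If $n\ge3$, the cut-off of Step 1 depends on six real variables, so $\|\check m\|_1\lesssim\rho^{-4}\le T^\sigma$. For $t\sim T$, Lemma \ref{linear} gives
$$
\|e^{it\Lambda(D)}\check f_j\|_\infty\lesssim T^{-1/2-c}\|f_j\|_{C^2}\lesssim T^{-1/2-c+4\sigma}\qquad(j=2,3).
$$
For $j\ge4$, this norm is $O(1)$. The Plancherel and H\"older inequalities at each time, followed by integration in $t$, give the bound $T^{-2c+10\sigma}$. So \eqref{smoothing} holds in both cases.

We now interpolate. Since $\|g\|_q\le T^{-\kappa(1-\theta_0)}$ and $\kappa\theta_0=\sigma/q$,
$$
\|\mathcal Ag\|_q\lesssim T^{4\delta-2\sigma/q}\,T^{-\kappa+\sigma/q}\le T^{-\kappa-\gamma}.
$$

It remains to bound $\mathcal Ag$ in $L^\infty$. Express $\xi_2$ in terms of the other frequencies and differentiate in $\xi$. This shows that $w_*\mathcal Ag$ has $C^1$ norm $O(T^3)$, so $\|\mathcal Ag\|_{C^{1/2}}\lesssim T^3$. If $|\mathcal Ag(\xi)|\ge1/T$, then $|\mathcal Ag|$ stays above half this value on a disc of radius $\sim T^{-8}$. Therefore
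$$
\|\mathcal Ag\|_\infty\lesssim T^{-1}+T^{16/q}\|\mathcal Ag\|_q\lesssim T^{-\kappa-\gamma+16/q}.
$$
Thus $w_*\mathcal Ag$ is $O(T^{-\gamma})$ times a regular atom, which completes the proof. \qed

\subsection{Intermediate estimates}\label{secinter}

\begin{lemma}\label{curve}
Let $K$ be a ball of the covering, $w_1,w_2$ weights for its source indices, and $\Delta$ a disc of radius $r\lesssim1$. Then, uniformly in $\xi$ and $\mu$,
$$
\int_\Delta\one_K\,\one_{|\phi-\mu|\le h}\,\one_{|\nabla_\eta\phi|\ge\rho/2}\;w_1(\eta)w_2(\xi-\eta)\,d\eta\lesssim h\rho^{-1}r^{1/2}.
$$
\end{lemma}

\begin{proof}
At least one of the two weights is bounded on $K$. So their product is $O(|\eta-\eta_*|^{-1/2})$ for some point $\eta_*$. Write $\eta=(\eta^1,\eta^2)$. By symmetry, it is enough to consider the region $|\partial_{\eta^1}\phi|\ge\rho/4$. For fixed $\eta^2$, the domain of integration consists of $O(1)$ intervals by (S1), each of length $O(h/\rho)$. Finally, the integral of $|\eta^2-\eta_*^2|^{-1/2}$ over an interval of length $2r$ is $O(r^{1/2})$.
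\end{proof}

\begin{lemma}\label{radon}
Let $T^{-1/4}\le\varrho\le1$, and let $b(\xi,\eta)$ be supported in $K\cap\{|J|\ge\varrho\}$. The operator with kernel
$$
b(\xi,\eta)\int\chi(t/T)\,e^{it(\phi(\xi,\eta)-\mu)}\,dt
$$
has norm $O(\varrho^{-C}T^{-1/2}\|b\|_{C^4})$ on $L^2$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Normalize $\|b\|_{C^4}=1$. The kernel is $O(T^{-10})$ where $|\phi-\mu|\gtrsim\varrho$. We may thus insert a smooth cut-off, and assume that $|\phi-\mu|\ll\varrho$ on the support of $b$. Take $\chi_0\in C_0^\infty(1,2)$ with integral $1$. The time integral equals
$$
T\iint e^{iT\Psi}\,s\,\chi_0(s)\chi(ss')\,ds\,ds',\qquad\Psi\df ss'(\phi-\mu).
$$
In the variables $x=(s,\xi)$ and $y=(s',\eta)$ of $\R^3$,
$$
|\det\nabla_x\nabla_y\Psi|=(ss')^2\,\big|J+(\phi-\mu)\det\nabla_\xi\nabla_\eta\phi\big|\gtrsim\varrho.
$$
It suffices to show that the oscillatory integral operator on $L^2(\R^3)$ with phase $T\Psi$ and amplitude $s\chi_0(s)\chi(ss')b$ has norm $O(\varrho^{-C}T^{-3/2})$. Indeed, one can then test it on functions which do not depend on $s$ and $s'$ on the support of the amplitude.

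This bound is H\"ormander's theorem \cite{Ho}, and we only need to follow the dependence on $\varrho$. Split the amplitude into $O(\varrho^{-6})$ pieces, supported in cubes whose side is a small multiple of $\varrho$. On each cube, $\Psi(x,\cdot)-\Psi(x',\cdot)$ has gradient of size at least a constant times $\varrho|x-x'|$, and all its derivatives are $O(|x-x'|)$. After four integrations by parts, the product of the operator with its adjoint has kernel $O(\varrho^{-C}\langle T(x-x')\rangle^{-4})$. Schur's test concludes the proof.
\end{proof}

For the next two lemmas, fix a smooth function $0\le\zeta\le1$, supported in the interior of $\Omega$ and equal to $1$ on $\Omega_0$. Take a smooth, even $\psi\ge0$ supported in $\{\frac12\le|s|\le2\}$, such that the functions $\psi_\lambda\df\psi(\det H/\lambda)$, for $\lambda\in2^\Z$, add up to $1$ almost everywhere. Only $\lambda\lesssim1$ contribute. Omitting the index, set
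$$
G_\lambda(t,x)\df\int e^{i(x\cdot\xi+t\Lambda(\xi))}\psi_\lambda(\xi)\zeta(\xi)\,d\xi.
$$

\begin{lemma}\label{linear}
For $S\ge2$,
$$
\int_{-S}^S\|G_\lambda(t)\|_\infty\,dt\lesssim\lambda^{-1+c}\log S.
$$
Moreover, $\|e^{it\Lambda(D)}\check f\|_\infty\lesssim\langle t\rangle^{-1/2-c}\|f\|_{C^2}$ if $f$ is supported in $\Omega_0$.
\end{lemma}

\begin{proof}
We claim that, for some $0<b\le\frac12$,
\begin{equation}\label{three}
\|G_\lambda(t)\|_\infty\lesssim\left\{\begin{array}{ll}
\lambda&\text{for all }t,\\
\lambda^{1+b}&\text{if }|t|\ge\lambda^{-3/2},\\
|t|^{-1}\lambda^{-1/2}&\text{if }|t|\ge\lambda^{-2-b/2}.
\end{array}\right.
\end{equation}
Integration in $t$ gives the first assertion. Summation in $\lambda$ gives, for $|t|\ge1$,
$$
\sum_\lambda\|G_\lambda(t)\|_\infty\lesssim|t|^{-2/3}+|t|^{-\frac{1+b}{2+b/2}}+|t|^{-3/4}.
$$
The second assertion follows, since $\|\check f\|_1\lesssim\|f\|_{C^2}$.

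To prove \eqref{three}, let $t>0$ and $X=x/t$. By (H1), the part of $\operatorname{Supp}\psi_\lambda$ in a disc of radius $r\lesssim1$ has measure $O(\lambda r)$. This gives the first bound.

For the second, cut the integral smoothly at $|\nabla\Lambda+X|\sim\lambda^{1/4}$. In the outer region, each integration by parts gains $(t\lambda^{5/4})^{-1}\le\lambda^{1/4}$. By (H1) and Lemma \ref{finite}, the inner region lies in $O(1)$ discs of radius $O(\lambda^b)$. It therefore contributes $O(\lambda^{1+b})$.

For the third, note that (H1) implies $H\ne0$ everywhere. Use a finite partition of unity in $(\xi,X)$. Non-stationary pieces are $O((t\lambda)^{-L})$ for every $L$. On each remaining piece, $\partial_1^2\Lambda\ne0$ after a rotation, and the Morse lemma provides analytic coordinates $(z,y)$ in which
$$
\Lambda+X\cdot\xi=\pm z^2+g(y,X),\qquad\partial_y^2g=\frac{\det H}{\partial_1^2\Lambda}\Big|_{z=0}.
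$$
Cut smoothly at $|z|\sim c_0\lambda$, with $c_0$ a small constant. By integration by parts in $z$, the outer part is $O((t\lambda^2)^{-L})$, hence $O(1/t)$ in the range considered.

In the inner part, $|\partial_y^2g|\sim\lambda$ on the support of the amplitude. By (S1), for fixed $z$ this support lies in $O(1)$ intervals on which $|\det H|\sim\lambda$, and the amplitude has bounded variation in $y$. The same holds for $\lambda$ times its $z$-derivative. Van der Corput's lemma shows that the integral $I(z)$ in $y$ satisfies
$$
|I(z)|+\lambda|I'(z)|\lesssim(t\lambda)^{-1/2}.
$$
A second application of that lemma, in $z$ on an interval of length $O(\lambda)$, gives $t^{-1}\lambda^{-1/2}$.
\end{proof}

\begin{lemma}\label{trilinear}
Let $w_1,w_2,w_3$ be weights for any three indices, let $E$ be $r$-thin, and let $0<h\le\frac12$. Then, uniformly in $\tau$ and $\xi$,
$$
\int_{\substack{\xi_1+\xi_2+\xi_3=\xi\\ \xi_j\in\Omega_0}}\one_{|\sum_j\Lambda_{a_j}(\xi_j)-\tau|\le h}\;\one_E(\xi_1)\prod_{j=1}^3w_j(\xi_j)\lesssim r^c\,h|\log h|.
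$$
This includes the case $E=\Omega_0$, $r=1$.
\end{lemma}

\begin{proof}
For $F\ge0$, define the monotone and subadditive quantity
$$
[F]\df|\log h|^{-1/3}\inf\Big\{\|e^{it\Lambda(D)}\check U\|_{L^3_{t,x}(|t|\le1/h)}:\ U\in L^2(\Omega),\ U\ge F\one_{\Omega_0}\Big\}.
$$
We majorize the three factors by such functions $U$, and use the Fej\'er kernel:
$$
\one_{|s|\le h}\lesssim h\int_{|t|\le1/h}(1-h|t|)e^{its}\,dt.
$$
The frequency integral becomes the Fourier transform of a product of three linear waves. By H\"older's inequality, the expression in the lemma is $O(h|\log h|\,[w_1\one_E]\,[w_2]\,[w_3])$. It is thus enough to prove that $[w\one_E]\lesssim r^c$.

The inequality $\|\cdot\|_3^3\le\|\cdot\|_2^2\|\cdot\|_\infty$ and Lemma \ref{linear} give $[\psi_\lambda]^3\lesssim\lambda^c$.

Next, let $E$ be any set and $E_r$ its $r$-neighborhood. Choose $U$ with $\one_E\le U\le\one_{E_r}$ and $|\partial^\alpha U|\lesssim r^{-|\alpha|}$. Then
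$$
\|\check U\|_1\lesssim\|U\|_2^{1/2}\|U\|_{H^2}^{1/2}\lesssim r^{-1}|E_r|^{1/2}.
$$
The wave associated with $U\psi_\lambda\zeta$ is a multiple of $\check U*G_\lambda(t)$. The same argument therefore gives
\begin{equation}\label{capacity}
[\one_E\psi_\lambda]^3\lesssim\lambda^{-1}r^{-1}|E_r|^{3/2}.
\end{equation}

If $E$ is $r$-thin, then $|E_r|\lesssim r$. Use \eqref{capacity} for $\lambda\ge r^{1/4}$, and the bound on $[\psi_\lambda]$ for smaller $\lambda$. Summing gives $[\one_E]\lesssim r^c$.

Finally, let $\Delta_s$ be the disc of small radius $s$ centered at the singular point of $w$. Since $|\det H|\gtrsim1$ there, \eqref{capacity} gives $[\one_{\Delta_s}]\lesssim s^{2/3}$. A dyadic decomposition of $w$ then yields
$$
[w\one_E]\lesssim s^{-1/2}[\one_E]+\sum_{2^{-j}\le2s}2^{j/2}[\one_{\Delta_{2^{-j}}}]\lesssim s^{-1/2}r^c+s^{1/6}.
$$
All the series of majorants used here converge in $L^2$. We conclude by choosing $s\sim r^c$.
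\end{proof}

\section{Global existence and scattering}\label{secglobal}

\subsection{The a priori estimate}

We first remove the quadratic interactions away from $\mathcal T$. By a partition of unity, write each quadratic symbol as $m'+\sum_Km_K$, where $m_K$ is supported in the ball $K$ and $m'$ vanishes near $\mathcal T$. Let $\mathcal Q$ be the bilinear map with symbols $\sum_Km_K$, and $\mathcal B$ the one with the smooth symbols $m'/(i\phi)$. Set
$$
v\df u-\mathcal B(u,u).
$$
Then $(\partial_t-i\Lambda(D))v$ is the sum of $\mathcal Q(u,u)$ and of finitely many pseudo-products of degree at least $3$ in $u$. Let $n_0=\lceil30/\kappa\rceil+2$. Substituting $u=v+\mathcal B(u,u)$ finitely many times, we obtain
\begin{equation}\label{normal}
(\partial_t-i\Lambda(D))v=\mathcal Q(v,v)+\sum_{3\le n<n_0}\mathcal Q_n(v,\dots,v)+\mathcal E(u).
\end{equation}
Here $\mathcal Q_n$ is a finite sum of pseudo-products of degree $n$, and $\mathcal E$ is a finite sum of pseudo-products of degree at least $n_0$.

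Define the profile, in Fourier space, by $f(t)\df e^{-it\Lambda}\widehat v(t)$. For $R=2,4,8,\dots$, let $\chi_R(t)=\chi(t/R)$, and let $\chi_1=1-\sum_{R\ge2}\chi_R$ on $[0,\infty)$. Set
$$
F_R^t(\mu)\df\int_0^te^{-it'\mu}\chi_R(t')\,\partial_tf(t')\,dt',
$$
so that
\begin{equation}\label{sum}
f(t)=f(0)+\sum_RF_R^t(0).
\end{equation}
The quantity which we control is
$$
\mathcal Z(t)\df\|u(t)\|_2+\sup_{R,\mu}\ \langle\mu\rangle^{1/2}\|F_R^t(\mu)\|_{X_R}.
$$

It is finite and continuous as long as the solution exists. Indeed, on a compact time interval only finitely many $R$ occur, and $\partial_tf$, $\partial_t^2f$ are bounded in $L^\infty_\xi$. Hence
$$
\|F_R^t(\mu)-F_R^{t'}(\mu)\|_\infty\lesssim\min(|t-t'|,|\mu|^{-1}),
$$
and continuity follows from \eqref{embed}.

\begin{proposition}\label{apriori}
Let $\epsilon$ be small enough. If $\|u_0\|_{L^{2,M+2}}\le\epsilon$ and $\mathcal Z\le2\epsilon$ on $[0,t_*]$, then
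$$
\mathcal Z(t_*)\le\epsilon+C\epsilon^2\qquad\text{and}\qquad\|u(t_*)\|_\infty\le C\epsilon\langle t_*\rangle^{-\kappa/10},
$$
with $C$ independent of $t_*$ and $\epsilon$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Take $s=M+2$ and $\beta=\kappa/10$. By Proposition \ref{apriori} and continuity, $\mathcal Z\le2\epsilon$ on the maximal interval of existence. The solution is bounded in $L^2$, so it is global. For $t'\ge t$, the terms with $2R\le t$ in \eqref{sum} are the same at times $t$ and $t'$. By \eqref{embed},
$$
\|f(t')-f(t)\|_2\lesssim\epsilon\langle t\rangle^{-\kappa}.
$$
So $f(t)$ converges at this rate to a limit $\widehat{u_\infty}$. Finally, $\|u-v\|_2\lesssim\|u\|_2\|u\|_\infty\lesssim\epsilon^2\langle t\rangle^{-\beta}$.
\end{proof}

\subsection{Proof of Proposition \ref{apriori}}

Throughout, $0\le t\le t_*$.

\step{Step 1: propagation speed.} We first prove that
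\begin{equation}\label{moments}
\|u(t)\|_{L^{2,j}}\lesssim\epsilon\langle t\rangle^{(1+\gamma)j}\qquad(0\le j\le M).
\end{equation}
Let $e(t,r)=\|u(t)\|_{L^2(|x|>r)}$, and let $\lambda\ge1$ be an integer. In Duhamel's formula, split every occurrence of $u$ into its parts in $|x|\le r$ and in $|x|>r$. The pseudo-products, and the contractions $e^{i\tau\Lambda(D)}\zeta(D)$ for $|\tau|\le1$, have rapidly decaying kernels. So, for $t\le t'\le\min(t+1,t_*)$ and any $L$,
$$
e(t',r+\lambda)\le A+C\sup_{t\le t''\le t'}e(t'',r)^2,\qquad A\df e(t,r)+C_L\epsilon\lambda^{-L}.
$$
The numbers $e_j=\sup_{t'}e(t',r+j\lambda)$ are at most $2\epsilon$, and satisfy
$$
e_{j+1}\le A+Ce_j^2\le A+e_j/2.
$$
Hence $e_\lambda\le2A+2^{1-\lambda}\epsilon\le3A$, if $C_L$ is large enough. One more iteration gives
\begin{equation}\label{onestep}
e(t',r+2\lambda^2)\le A+9CA^2.
\end{equation}

Now let $r\ge C_0\langle t\rangle^{1+\gamma}$, with $C_0$ large. Take $\lambda=\lfloor r^{\gamma/4}\rfloor$, so that $2\lambda^2\lceil t\rceil\le r/2$, and take $L=4(M+2)/\gamma$. Start from $e(0,r/2)\lesssim\epsilon r^{-M-2}$ and apply \eqref{onestep} on $\lceil t\rceil\le r$ consecutive time intervals. By induction, the bound after $j$ steps is $O((j+1)\epsilon r^{-M-2})$, because the quadratic term stays below $\epsilon r^{-M-2}$. Thus $e(t,r)\lesssim\epsilon r^{-M-1}$, which implies \eqref{moments}.

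The right-hand side of \eqref{normal} and its time derivative are sums of pseudo-products of degree at least $2$ in $u$. We estimate them in weighted $L^1$ by \eqref{moments}, and obtain
$$
\|\partial_tf\|_{C^j}+\|\partial_t^2f\|_{C^j}\lesssim\epsilon^2\langle t\rangle^{(1+\gamma)j}.
$$
Integrating by parts in time when $|\mu|\ge1$, we get
\begin{equation}\label{crude}
\langle\mu\rangle\|F_R^t(\mu)\|_{C^j}\lesssim\epsilon^2R^{1+(1+\gamma)j}\qquad(0\le j\le M).
\end{equation}
In particular,
\begin{equation}\label{Ybound}
\|f(0)\|_{Y_1}+\langle\mu\rangle^{1/2}\|F_R^t(\mu)\|_{Y_R}\lesssim\epsilon.
\end{equation}

\step{Step 2: weak decay.} We estimate each term of \eqref{sum} either by \eqref{embed}, or by Lemma \ref{linear} and \eqref{Ybound}. This gives
$$
\|v(t)\|_\infty\lesssim\epsilon\sum_R\min\big(R^{-\kappa},\langle t\rangle^{-1/2}R^4\big)\lesssim\epsilon\langle t\rangle^{-\kappa/10}.
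$$
Since $\|u-v\|_\infty\lesssim\epsilon\|u\|_\infty$, the same bound holds for $u$.

\step{Step 3: the easy terms.} We must show that, for every dyadic $T\ge1$,
\begin{equation}\label{goal}
\langle\mu\rangle^{1/2}\|F_T^{t_*}(\mu)\|_{X_T}\lesssim\epsilon^2.
\end{equation}
For $T=1$, this follows from \eqref{crude}. For $T\ge2$, we consider the terms of \eqref{normal} one by one. By Step 2 and the choice of $n_0$,
$$
\|\mathcal E\|_1+\|\partial_t\mathcal E\|_1\lesssim\|u\|_2^2\|u\|_\infty^{n_0-2}\lesssim\epsilon^2\langle t\rangle^{-3}.
$$
So the contribution of $\mathcal E$ is $O(\epsilon^2T^{-2}\langle\mu\rangle^{-1})$ in $L^\infty_\xi$. This is enough by \eqref{embed}.

\step{Step 4: the main terms.} Set
$$
\omega_S(\mu)\df\frac1{2\pi}\int_0^Se^{-it\mu}\,dt,\qquad\text{so that}\quad|\omega_S(\mu)|\lesssim\frac1{|\mu|+1/T}\quad\text{if }S\le2T.
$$
Let $S=\min(t_*,2T)$. For $0\le t\le S$, Fourier inversion in time gives
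\begin{equation}\label{modulated}
f(t)=f(0)+\sum_{R\le2T}\int e^{it\mu'}\omega_{2T}(\mu')F_R^{t_*}(\mu')\,d\mu'.
\end{equation}
The integrals converge absolutely by \eqref{Ybound}. The right-hand side is defined for all $t\in\R$; call it $\widetilde f(t)$.

Consider one of the pseudo-products of $\mathcal Q$ or $\mathcal Q_n$, and set
$$
\Gamma(\mu)(\xi)\df\int_\R\chi_T(t)\int_{\xi_1+\dots+\xi_n=\xi}e^{it(\phi-\mu)}\,m\,\prod_{j=1}^n\widetilde f_{a_j}(t,\xi_j)\,dt.
$$
Its contribution to $F_T^{t_*}$ is the convolution $\omega_S*\Gamma$. By \eqref{modulated}, $\Gamma(\mu)$ is a sum of $O((\log T)^n)$ terms of the form
$$
\int B_T^{\mu-\mu_1-\dots-\mu_n}\big(F_{R_1}^{t_*}(\mu_1),\dots,F_{R_n}^{t_*}(\mu_n)\big)\prod_j\omega_{2T}(\mu_j)\,d\mu_j,
$$
in which some of the arguments may be replaced by $f(0)$, with $\mu_j=0$. We apply Proposition \ref{multi}, the bound \eqref{Ybound}, and the inequality
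$$
\int\frac{\langle\mu'\rangle^{-1/2}\,d\mu'}{(|\mu'|+1/T)\langle\mu-\mu'\rangle^{3/2}}\lesssim\frac{\log T}{\langle\mu\rangle^{3/2}}.
$$
Minkowski's inequality is available in $X_T$, since its unit ball is convex and closed in $L^2$. We obtain
$$
\|\Gamma(\mu)\|_{X_T}\lesssim\epsilon^n\,\frac{(\log T)^{2n}}{T^{\gamma}\langle\mu\rangle^{3/2}},\qquad\|\omega_S*\Gamma(\mu)\|_{X_T}\lesssim\epsilon^n\,\frac{(\log T)^{2n+1}}{T^{\gamma}\langle\mu\rangle}.
$$
This proves \eqref{goal}.

\step{Step 5: the $L^2$ norm.} By \eqref{sum}, \eqref{goal} and \eqref{embed}, $\|f(t_*)-f(0)\|_2\lesssim\epsilon^2$. Also $\|u-v\|_2\lesssim\epsilon^2$ at times $0$ and $t_*$. Therefore $\|u(t_*)\|_2\le\epsilon+C\epsilon^2$, and the proof is complete. \qed

\section{Application to anharmonic crystals}\label{seccrystal}

Let $y(t,x)\in\R$ be the displacement of the atom at $x\in\Z^2$. Consider Newton's equations
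\begin{equation}\label{crystal}
\partial_t^2y(x)+\sum_{x'}\alpha(x-x')\,y(x')=W\big((y(x+x'))_{|x'|\le L}\big).
\end{equation}
The couplings $\alpha$ are real, even and finitely supported. The anharmonic force $W$ is a real polynomial without constant or linear terms. We assume that the crystal is pinned, which means that
$$
A(\xi)\df\sum_x\alpha(x)e^{-ix\cdot\xi}>0\quad\text{on }\mathbb T^2.
$$

\begin{corollary}
Let $d\ge240$. For all positive even trigonometric polynomials $A$ of degree at most $d$, outside a relatively closed set of measure zero, there are $s,\beta>0$ with the following property. For every $W$, data $(y,\partial_ty)(0)$ which are sufficiently small in $L^{2,s}(\Z^2)$ give a global solution of \eqref{crystal}. This solution decays in $\ell^\infty$, and approaches in $\ell^2$ a solution of the linearized equation, both at the rate $t^{-\beta}$.
\end{corollary}

\begin{proof}
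Set $\Lambda=\sqrt A$ and $u=\partial_ty+i\Lambda(D)y$. Then $y=(2i\Lambda(D))^{-1}(u-\bar u)$ and $\partial_tu-i\Lambda(D)u=W$, which is of the form \eqref{system}. Taking the square root is a diffeomorphism on jets of positive functions. So the family $A\mapsto\sqrt A$ is rich in the sense of Section \ref{secrich}. Proposition \ref{richprop} and Theorem \ref{main} apply.
\end{proof}

These crystals can have space-time resonances. Suppose that $A(2\eta)>4A(\eta)$ for some $\eta$. The opposite inequality holds at $\eta=0$, so $\Lambda(2\eta)=2\Lambda(\eta)$ somewhere. This is the second harmonic resonance, discussed for water waves in \cite{BG2}. The condition is open in $A$. It holds, for instance, for $A=\frac14+(2-\cos\xi^1-\cos\xi^2)^2$ at $\eta=(\frac\pi3,0)$.

\section{Appendix: genericity of the assumptions}

\subsection{Rich families}\label{secrich}

We treat general and even dispersion relations together. In the general class, the \emph{orbit} of a mode $p$ is $\{p,\bar p\}$. In the even class, the orbit of $(a,\xi)$ is $\{(\pm a,\pm\xi)\}$, with independent signs. A mode is \emph{special} if we are in the even class and $\xi=-\xi$. There are finitely many special modes, and the derivatives of $\Lambda$ of odd order vanish there.

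Let $\Lambda^P(\xi)$ be analytic in $(P,\xi)$, with $P$ in an open subset $U$ of a Euclidean space. We call this family \emph{rich} if, for any set of at most $20$ modes in distinct orbits, the map sending $P$ to the $4$-jets of $\Lambda^P$ at these modes is a submersion. At special modes, only the derivatives of even order are recorded.

The families of Theorem \ref{generic} are rich. To see this, let $z_1,\dots,z_k$ be distinct points, with $k\le40$. The products of $\prod_{j\ne i}|\xi-z_j|^6$ by the polynomials of degree at most $4$ realize every $4$-jet at $z_i$. Their $4$-jets at the other points vanish, and their degree is at most $238$. On the torus, replace $|\xi|^2$ by $2-\cos\xi^1-\cos\xi^2$, and use polynomials in $\sin(\xi^1-z_i^1)$ and $\sin(\xi^2-z_i^2)$. In the even class, interpolate at the points $\pm z_j$ and take the even part. Theorem \ref{generic} is therefore a consequence of the following statement.

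\begin{proposition}\label{richprop}
In a rich family, {\rm(H1)--(H5)} hold, and chains have length at most $2$, for all $P$ outside a relatively closed subset of $U$ of measure zero.
\end{proposition}

\subsection{Counting dimensions}

We restrict $P$ to a closed ball, so that all the sets below are subanalytic. Each property in Proposition \ref{richprop} can be written with finitely many quantifiers, since a subanalytic set is finite exactly when it is discrete. So the set of bad $P$ is subanalytic. By (S3), it is enough to show that it has measure zero.

A \emph{configuration} is a list of at most $20$ modes, and possibly some real parameters, subject to conditions on the jets of $\Lambda^P$. We always split into finitely many cases, by prescribing the indices, the special modes, and the identities which place two modes in the same orbit. In each case, the frequencies and parameters range over a subanalytic set.

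The \emph{excess} is the dimension of this set minus the codimension of the conditions in the space of jets. Conditions on values, on first derivatives and on higher derivatives are counted successively. By richness and (S3), a configuration of negative excess occurs only for a null set of $P$. We then say that it is \emph{excluded}. Countably many configurations may be excluded at once.

Choose a representative in each orbit. For a triad, $\xi_1+\xi_2-\xi_3$ is an integer linear form in the frequencies of the representatives: we call it the \emph{momentum form}. Similarly, $\phi$ is an integer linear form in their values of $\Lambda$: we call it the \emph{energy form}. In both forms the sum of the coefficients is odd, so neither vanishes.

Consider a configuration of time resonant triads. Suppose that it has $k$ non-special orbits, and that its velocities take $n_V$ non-zero values up to sign. Let $r_\Lambda$ be the rank of its energy forms, and $r_\xi$ the rank of its momentum forms restricted to the non-special orbits. The frequencies range over a set of dimension at most $2(k-r_\xi)$. There are $r_\Lambda$ conditions on values and $2(k-n_V)$ conditions on gradients. Hence
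\begin{equation}\label{excess}
\text{excess}\le2n_V-2r_\xi-r_\Lambda.
\end{equation}

Finally, call a point of the plane \emph{marked} if one of its coordinates is rational. An infinite subanalytic planar set contains infinitely many marked points, because one of its projections contains an interval.

\subsection{Proof of Proposition \ref{richprop}}

\underline{Step 1: assumption (H1).} At a non-special mode, the equations $\det H=0$, $\nabla\det H=0$ have codimension $3$. Indeed, $H=0$ is three conditions; and if $H$ has kernel $\R e$, the equation $\nabla\det H=0$ reads $\nabla\partial_e^2\Lambda=0$. So these equations are excluded. So are the equation $\det H=0$ at a special mode, and the equation $\Lambda_a(0)=0$.

If a fiber of $\nabla\Lambda_a$ is infinite, it contains three marked, non-special frequencies in distinct orbits. They depend on $3$ parameters, and the equality of their velocities is $4$ conditions. This is excluded.

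\step{Step 2: a single resonance.} We claim that triads of $\mathcal R$ with $n_V\le1$ are excluded. Here $r_\Lambda=1$, so by \eqref{excess} the only case to examine is $n_V=1$, $r_\xi=0$. In that case one mode is special, and the other two lie in the same orbit and have non-zero velocity. Since $V_1=V_2$, these two modes are the sources. Two modes of an orbit with the same non-zero velocity are equal or conjugate. As their momenta cancel, $p_2=\bar p_1$. This forces $\Lambda_{a_3}(0)=0$, which was excluded.

Every triad of $\mathcal R$ therefore satisfies
\begin{equation}\label{clean}
V_1\ne0,\qquad V_3\ne0,\qquad V_1\ne\pm V_3,\qquad p_2\ne\bar p_1.
\end{equation}
In particular $\nabla_\xi\phi\ne0$, no mode is special, and the sources are either equal or in different orbits. Each of the two forms of the triad can be written $\mathsf s-\mathsf o$. Here $\mathsf s$ involves only the sources and has $\ell^1$ norm $2$, while $\mathsf o$ involves only the outcome and has $\ell^1$ norm $1$.

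\step{Step 3: assumption (H2).} By \eqref{excess}, a triad of $\mathcal R$ has excess at most $1$. A degenerate one has excess at most $0$, so any further independent condition on its jets is excluded. This applies to $H_1+H_2=0$ and to $\det H_3=0$.

It also applies to the failure of each inequality in (H2). If $p_1\ne p_2$, the third derivatives at the two sources are free, and so is $H_2$ when $H_1+H_2$ is fixed. If $p_1=p_2$, then $\partial_e^4\Lambda$ and $\nabla\partial_e^2\Lambda$ are free.

\step{Step 4: assumption (H3).} Consider triads of $\mathcal R$ whose source velocities are distinct up to sign. Their forms $\mathsf s_j-\mathsf o_j$, of either kind, are linearly independent. Indeed, the $\mathsf s_j$ have disjoint supports, so for $(x_j)\ne0$,
$$
\Big\|\sum x_j\mathsf s_j\Big\|_{\ell^1}=2\sum|x_j|>\Big\|\sum x_j\mathsf o_j\Big\|_{\ell^1}.
$$
By \eqref{clean}, this applies to a chain of length $2$. Such a chain has $n_V\le3$ and $r_\xi=r_\Lambda=2$, so its excess is at most $0$. The degeneracy of its first triad is then excluded. Thus no mode of $\mathcal D$ is a source of a triad of $\mathcal R$. By symmetry, no mode of $\mathcal D$ lies in the orbit of such a source.

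For a chain of length $3$, let $W_1,W_2,W_3$ be the source velocities and $W_4$ the velocity of the last outcome, all taken up to sign. Consecutive ones are different. If $W_1\ne W_3$, both ranks are $3$ by the argument above. If $W_1=W_3$ and $W_4\ne W_2$, both ranks are again $3$, because the last outcome appears only in the last form. In these cases the excess is at most $8-9$. In the remaining case $n_V=2$, and the excess is at most $4-6$. So chains of length $3$ are excluded.

It remains to exclude a time resonant triad with sources $p,p'\in\mathcal D$. If $p$ and $p'$ lie in the same orbit, take one degenerate triad with outcome $p$; its excess is at most $0$. Otherwise, take two degenerate triads with outcomes $p$ and $p'$. Their forms have rank $2$, since each outcome appears in only one of them. If their source velocities agree up to sign, the excess is at most $6-6-1$, which is excluded. If not, their sources lie in disjoint sets of orbits, the two degeneracy conditions are independent, and the excess is at most $8-6-2=0$.

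Now add the time resonant triad. Its frequencies are determined by $p$ and $p'$, so it suffices to see that its energy form is independent of the previous ones. In any combination of the previous forms, the $\ell^1$ norm outside the orbits of $p,p'$ is twice the $\ell^1$ norm on these orbits. The new form is a non-zero integer vector whose norm outside these orbits is at most $1$. So it is not such a combination.

\step{Step 5: assumption (H4).} Fix a value of $P$ which has not been excluded so far. Choose $0<\mu_0<\min_a|\Lambda_a(0)|$ so small that the triads of $\mathcal S$ with $|\phi|\le\mu_0$ satisfy \eqref{clean}, and that only finitely many of them have a given outcome. This is possible by compactness and Lemma \ref{local}(iii).

Suppose that (H4) fails for some $p_3,\mu,\mu'$, and put $\tau=\Lambda(p_3)+\mu$. We have an infinite subanalytic set of triads with
\begin{equation}\label{level}
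\xi_1+\xi_2=\xi_3,\qquad\Lambda(p_1)+\Lambda(p_2)=\tau.
\end{equation}
By (H1), infinitely many of them have $V_1$ marked. After discarding finitely many, we may assume that the sources are not special, that $\xi_1\ne\xi_2$, and that $V_1\ne V_2$ and $V_2\ne V_3$. The choice of $\mu_0$ ensures that $p_2\ne\bar p_1$. So the form $\Lambda(p_1)+\Lambda(p_2)$ does not vanish.

Suppose first that $J=0$ for infinitely many of these triads. Choose six of them, such that no two have a source orbit in common. Treat $\xi_3$, $\tau$ and $V_3$ as $5$ free parameters. Each pair of sources contributes $2$ dimensions and $3$ conditions: the second equation of \eqref{level}, the rational coordinate of $V_1$, and $J=0$, which is a non-trivial linear equation for $H_2$. The excess is at most $5-6$.

Suppose next that $p_1\in\mathcal O_{\mu'}$ for infinitely many of them. For each one, choose a triad $(p',p'';p_1)\in\mathcal S$ with phase $\mu'$. By (H1), a given mode occurs in only finitely many of the quadruples $(p',p'',p_1,p_2)$. So we can choose five quadruples such that no two have an orbit in common. Treat $\xi_3$, $\tau$ and $\mu'$ as $4$ free parameters.

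For fixed parameters, the triad $(p',p'';p_1)$ has excess at most $1$, and it determines $p_2$. The rational coordinate of $V_1$ is one more condition. The second equation of \eqref{level} is another: its form is an integer vector of norm $2$, so it is not a multiple of the energy form of $(p',p'';p_1)$, which has norm $3$ and a coefficient $\pm1$. The total excess is at most $4-5$. Both possibilities are thus excluded.

\step{Step 6: assumption (H5).} If (H5) fails for some $\xi$, then by (H1) the common velocities of the triples form an infinite set. Choose three triples whose velocities are marked, non-zero, and distinct up to sign. Treat $\xi$ as $2$ free parameters. The total frequency of a triple is a non-zero form, since the sum of its coefficients is odd. So a triple with $k$ orbits contributes $2(k-1)$ dimensions and $2(k-1)+1$ conditions. The excess is at most $2-3$, which completes the proof. \qed

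\end{document}
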